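\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ER}{\mathtt{R}}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Interior gradient estimates in planar nonuniform ellipticity]{Necessary and sufficient conditions for interior gradient estimates in planar nonuniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
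\subjclass[2020]{35B45, 35B65, 35J62, 35J93, 49N60}
\keywords{Regularity, Nonuniform Ellipticity, Hodograph Transform}

\begin{abstract}
We determine which elliptic equations $a^{ij}(Du)\partial_{ij}u=0$ in two variables admit interior gradient estimates, and compute the best estimate up to absolute constants. No structure condition is imposed. For coefficients depending arbitrarily on $(x,u,Du)$, the sharp condition on the ellipticity ratio $\ER$ is $\int^{\infty}t\dd t/\ER(t)=\infty$. This settles the borderline case $\mu=3$ for planar functionals with linear growth. In dimension $n\ge5$, Finn's gradient estimate for equations of minimal surface type is false.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
\noindent Which nonuniformly elliptic equations admit a pointwise interior gradient estimate? Ladyzhenskaya \& Ural'tseva gave sufficient conditions in 1970, and doubted that a simple criterion could cover all cases \cite[p.~686-687]{lu70}. De Filippis \cite{def26} recently showed that their balance between ellipticity and nonuniformity cannot be dropped, by constructing non-Lipschitz minimizers of
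\begin{equation}\label{ap}
w\mapsto\int(1+|Dw|^{p})^{1/p}\dd x,\qquad p>2.
\end{equation}
That construction is two-dimensional, and concerns one family of equations. Here we decide the question, in two variables, for every equation
\begin{equation}\label{eq}
\sum_{i,j=1}^{n}a^{ij}(Du)\,\partial_{ij}u=0.
\end{equation}
Our only assumption is
\begin{equation}\label{ass}
a\in C^{\infty}(\R^{n},\R^{n\times n}_{\rm sym}),\qquad a(z)>0\quad\mbox{for all }z\in\R^{n}.
\end{equation}
Solutions are understood to be of class $C^{2}$. The best interior gradient estimate for \eqref{eq} is the function
$$
\PP(M):=\sup\Big\{|Du(0)|\colon u\mbox{ solves \eqref{eq} in }B_{1},\ \osc_{B_{1}}u\le M\Big\}\in(0,\infty].
$$
By scaling, $|Du(x_{0})|\le\PP(M)$ for every solution in $B_{r}(x_{0})$ with oscillation at most $Mr$.

Let $n=2$. We compute $\PP$ from the \emph{linear} hodograph operator
$$
\LL V:=a^{22}(z)\partial_{11}V-2a^{12}(z)\partial_{12}V+a^{11}(z)\partial_{22}V,
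$$
which acts on functions of the gradient variable $z$. For a unit vector $e$ and $0\le t_{0}<t_{1}\le\infty$, let $\hh(e;t_{0},t_{1})\in[0,\infty]$ be the infimum of all $h$ for which some $C^{2}$-function $V$ satisfies
\begin{equation}\label{hdef}
\LL V\le0,\qquad|\langle z,e^{\perp}\rangle|\le V\le|\langle z,e^{\perp}\rangle|+h\qquad\mbox{in }\{t_{0}<\langle z,e\rangle<t_{1}\}.
\end{equation}
Finally, set
$$
\QQ(M):=\sup\big(\{M\}\cup\{P\in(M,\infty)\colon\hh(e;M,P)\le M\mbox{ for some }e\}\big).
$$

\begin{theorem}\label{t.1}
Let $n=2$ and assume \eqref{ass}. Then
\begin{equation}\label{two}
\tfrac14\,\QQ(M/24)\le\PP(M)\le\QQ(16M)\qquad\mbox{for all }M>0.
\end{equation}
Moreover, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item Interior gradient estimates hold, that is, $\PP(M)<\infty$ for all $M>0$.
\item Every uniformly bounded family of solutions in $B_{1}$ is locally equicontinuous.
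\item There is no half-plane $\{\langle z,e\rangle>t_{0}\}$, $|e|=1$, on which $\LL V\le0$ has a solution $V$ such that $V-|\langle z,e^{\perp}\rangle|$ is bounded.
\end{enumerate}
\end{theorem}

\noindent The constants in \eqref{two} do not depend on the equation. Since $\LL|\langle z,e^{\perp}\rangle|$ is the measure with density $2\langle a(z)e,e\rangle$ on the line $\R e$, the number $\hh$ is the supremum of a Green potential, and (iii) asks that this potential be unbounded in each half-plane. Thus (iii) is a test of Wiener type, and it involves large gradients only. A single explicit supersolution disproves it: Remark \ref{r.ap} does this for \eqref{ap}.

Ladyzhenskaya \& Ural'tseva asked for structural conditions. In terms of the ellipticity ratio, the quotient of the highest and the lowest eigenvalue of $a$, there is an exact one. It needs neither autonomy nor continuity of the coefficients.

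\begin{theorem}\label{t.2}
Let $\ER\colon[0,\infty)\to[1,\infty)$ be nondecreasing and $B_{r}(x_{0})\subset\R^{2}$. Let $u\in C^{2}(B_{r}(x_{0}))$ satisfy $\sum a^{ij}(x,u,Du)\partial_{ij}u=0$ at every point, where the matrix $a(x,u,Du)$ is symmetric and positive definite, with ellipticity ratio at most $\ER(|Du|)$. Then
\begin{equation}\label{osg}
\int_{0}^{|Du(x_{0})|}\frac{t\dd t}{\ER(t)}\le c\Big(\frac1r\osc_{B_{r}(x_{0})}u\Big)^{2}
\end{equation}
with an absolute constant $c$. In particular, interior gradient estimates hold if
\begin{equation}\label{div}
\int_{0}^{\infty}\frac{t\dd t}{\ER(t)}=\infty.
\end{equation}
If \eqref{div} fails, there is a smooth convex $F\colon\R^{2}\to\R$, with $\partial^{2}F(z)>0$ of ellipticity ratio at most $\ER(|z|)$, whose Euler-Lagrange equation has no interior gradient estimate.
\end{theorem}

\noindent Let us compare with earlier results. In the plane, gradient bounds that do not involve derivatives of the coefficients are classical in two situations. One is uniform ellipticity \cite{nir53}. The other is that of equations of minimal surface type, where $a$ is comparable, as a quadratic form, to $\mathbb{I}-z\otimes z/(1+|z|^{2})$; see Finn \cite{fin54,fin63}, Jenkins \& Serrin \cite{js63} and Simon \cite{sim77}. In all dimensions, \cite[Part I]{lu70} reaches subquadratic growth of the ratio under bounds on the derivatives of $a$. The quadratic case is treated in \cite{bdm69} and \cite[Part II]{lu70} for divergence form equations modelled on minimal surfaces. Theorem \ref{t.2} shows that in the plane quadratic growth suffices by itself, and so does $\ER(t)\approx t^{2}\log t$, while $\ER(t)\approx t^{2}\log^{1+\varepsilon}t$ does not. Estimate \eqref{osg} is also quantitatively sharp, see Section \ref{sharp.s}.

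\subsection{Linear growth and higher dimensions}
Let $F\in C^{2}(\R^{2})$ satisfy
\begin{equation}\label{lin}
\partial^{2}F(z)>0,\qquad c_{1}|z|-c_{2}\le F(z)\le c_{2}(1+|z|),
\end{equation}
with $c_{1},c_{2}>0$. The integrand $F$ is called $\mu$-elliptic if
\begin{equation}\label{mu}
(1+|z|)^{-\mu}\,\mathbb{I}\lesssim\partial^{2}F(z)\lesssim(1+|z|)^{-1}\,\mathbb{I}.
\end{equation}
Generalized minimizers of $\int F(Dw)\dd x$ have H\"older continuous gradient if $\mu<3$ \cite{bil03}. For each $\mu>3$, Gmeineder \cite{gme26} constructed a $\mu$-elliptic integrand with a minimizer that jumps. For $\mu=3$, Sobolev regularity is known \cite{bil03,bs13}, but $C^{1}$-regularity is open even in the plane, see Bildhauer \& Fuchs \cite[Remark 1.4 and Section 5]{bf26}. We settle this case, and obtain an alternative valid for every smooth integrand.

\begin{corollary}\label{c.1}
Let $F\in C^{2}(\R^{2})$ satisfy \eqref{lin}.
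\begin{enumerate}[\rm(a)]
\item If \eqref{mu} holds with $\mu=3$, every generalized local minimizer is of class $C^{1,\beta}_{\rm loc}$ for all $\beta<1$.
\item Let $F$ be smooth. If $a=\partial^{2}F$ satisfies {\rm(iii)}, every generalized local minimizer is smooth. Otherwise there is a bounded generalized minimizer in a disc that jumps along a whole diameter.
\end{enumerate}
\end{corollary}

\noindent The restriction to two variables is essential. If the coefficients depend on $x$, Theorem \ref{t.2} fails for $n\ge3$ already under uniform ellipticity, by Safonov's example \cite{saf87}; see also \cite{lst26}. That example says nothing about the autonomous equations \eqref{eq} considered by Finn, whose solutions can be compared with their own translates. Our last result shows that these fail too.

\begin{theorem}\label{t.3}
Let $n\ge5$, $\alpha\in(0,1)$, and $a_{0}(z):=\mathbb{I}-k(|z|^{2})z\otimes z$, where $k\in C^{\infty}([0,\infty))$ and $0\le tk(t)<1$. There is a matrix $a$ as in \eqref{ass}, with $c^{-1}a_{0}\le a\le c\,a_{0}$ and $c=c(n,\alpha)$, such that \eqref{eq} has a uniformly bounded sequence of solutions $u_{j}\in C^{\infty}(\bar B_{1})$ with $\sup_{B_{1/2}}|Du_{j}|\to\infty$. Moreover, for a certain boundary datum of class $C^{0,\alpha}$, the Dirichlet problem for \eqref{eq} has no solution in $C^{2}(B_{1})\cap C(\bar B_{1})$.
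\end{theorem}

\noindent The choice $k(t)=1/(1+t)$ gives an equation of minimal surface type, and $k=0$ gives a uniformly elliptic one. So for $n\ge5$ no bound on the ellipticity ratio implies gradient estimates for \eqref{eq}, and in this sense the doubt expressed in \cite{lu70} was justified. Remark \ref{r.open} lists what we leave open.

\subsection{Techniques}
In the example of \cite{def26} the gradient blows up along a segment. Our starting point is that, in the plane, a large gradient always comes with a segment. If $Du(0)=(0,P)$ and $P$ is large, the graph of $u$ rises above its tangent plane along a thin ridge, which runs for a definite length in the $x$-direction. This follows from counting nodal domains, an idea going back to Rad\'o \cite{rad33}. The ridge acts as a flat boundary in the interior of the domain: above it, $u$ obeys a comparison principle with every function whose $y$-derivative is positive enough and at most $P$.

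For Theorem \ref{t.1} we compare $u$ with the solution spanning a skew quadrilateral. This solution plays the role that Scherk's surface has in \cite{fin63}. Its Legendre transform again spans a skew quadrilateral and solves $\LL V=0$, which identifies its depth with the Green potential above. The same solution, used as a barrier from both sides, gives the converse. For Theorem \ref{t.2} we take instead a partial Legendre transform along the ridge, a classical tool for Monge-Amp\`ere equations \cite{sch90}. It produces a bounded function, convex in each variable, with $\Phi_{xx}\Phi_{tt}\ge1/\ER$. For Theorem \ref{t.3} we combine a homogeneous profile in the spirit of \cite{saf87} with the use of odd symmetry and barriers from \cite{bdg69}. The new point is an extra variable, whose partial derivative records the sign of the profile and so makes that sign visible to an autonomous equation.

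\subsubsection*{Organization of the paper.} Section \ref{pre} fixes notation and recalls the standard facts we use. Section \ref{quad.s} solves the quadrilateral problem and Section \ref{ridge.s} constructs the ridge. Sections \ref{p1.s}-\ref{p4.s} prove Theorems \ref{t.1} and \ref{t.2}, Corollary \ref{c.1} and Theorem \ref{t.3}, in this order.

\section{Preliminaries}\label{pre}
\subsection{Notation} We write $B_{r}:=B_{r}(0)$, $A:B:=\sum A^{ij}B^{ij}$ and $(e_{1},e_{2})^{\perp}:=(-e_{2},e_{1})$. The letter $c$ denotes constants that may change from line to line. In Sections \ref{quad.s}-\ref{p3.s}, points of the plane are $X=(x,y)$ and gradients are $z=(s,t)$. Equation \eqref{eq} is invariant under translations, addition of constants, and the maps $u\mapsto u(\lambda\,\cdot)/\lambda$, $\lambda\ne0$. A rotation of coordinates transforms $a$, $\LL$ and $e$ together, so when dealing with a fixed direction we may assume $e=(0,1)$. We then write $\hh(t_{0},t_{1})$, and $|\langle z,e^{\perp}\rangle|=|s|$. Note that $\hh$ does not increase when the strip in \eqref{hdef} shrinks.

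\subsection{Elliptic equations}\label{ell.s} We use the following facts.
\begin{enumerate}[(E1)]
\item Under \eqref{ass}, the difference of two solutions of \eqref{eq} solves a linear, locally uniformly elliptic equation with locally bounded coefficients and no zero order term. Hence it is constant near any local extremum, and the comparison principle holds in bounded domains \cite[Theorem 3.5]{gt}.
\item Under \eqref{ass}, for every ball $B$ and $g\in C^{\infty}(\partial B)$ there is a unique solution $u\in C^{\infty}(\bar B)$ of \eqref{eq} with trace $g$. Indeed, affine barriers bound the gradient on $\partial B$, comparison with translates extends the bound to $B$, and \cite[Theorem 13.8]{gt} applies.
\item Let $f$ be a nonconstant solution of $\LL f=0$ in a planar domain, with $Df(z_{0})=0$. Then $Df(z)=D\Pi(z-z_{0})+o(|z-z_{0}|^{m-1})$, where $\Pi\neq0$ is a homogeneous polynomial of degree $m\ge2$ solving the equation with coefficients frozen at $z_{0}$ \cite{hw53,ber55}. So $z_{0}$ is an isolated zero of $Df$, of index $1-m\le-1$. If the index is $-1$, then $\det D^{2}f(z_{0})<0$.
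\item If $w$ is continuous on the closure of a bounded planar open set, and is $C^{2}$ with $\det D^{2}w\le0$ inside, then its extrema are attained on the boundary. Otherwise $\pm w+\varepsilon|X|^{2}$ would have an interior maximum for small $\varepsilon>0$, and $D^{2}w$ would be definite there.
\end{enumerate}

\subsection{BV-Relaxation}\label{bv.s} Let $F$ satisfy \eqref{lin} and set $F^{\infty}(\xi):=\lim_{\tau\to\infty}F(\tau\xi)/\tau$. Both $F$ and $F^{\infty}$ are Lipschitz continuous, and strict convexity gives
\begin{equation}\label{rec}
\langle\partial F(z),\xi\rangle<F^{\infty}(\xi)\qquad\mbox{for all }z\in\R^{2},\ \xi\ne0.
\end{equation}
Given a disc $B$ with outer normal $\nu$, $g\in L^{1}(\partial B)$, and $w\in BV(B)$ with $Dw=\nabla w\dd X+D^{s}w$, set
$$
\mathcal{F}_{g}(w):=\int_{B}F(\nabla w)\dd X+\int_{B}F^{\infty}\Big(\frac{{\rm d}D^{s}w}{{\rm d}|D^{s}w|}\Big)\dd|D^{s}w|+\int_{\partial B}F^{\infty}((g-w)\nu)\dd\mathcal{H}^{1}.
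$$
This functional is convex and $L^{1}$-lower semicontinuous, and its sublevel sets are bounded in $BV(B)$ \cite{gms79,bil03}. Its minimizers are the generalized minimizers with datum $g$. By convexity and the Gauss-Green formula, a solution of the Euler-Lagrange equation that is smooth in $\bar B$ is a generalized minimizer for its own trace. We call $u\in BV_{\rm loc}(\Omega)$ a generalized local minimizer if it minimizes $\mathcal{F}_{g}$ in every disc $B\Subset\Omega$, with $g$ the outer trace of $u$. Generalized minimizers of any Dirichlet problem in $\Omega$ have this property.

\section{Skew quadrilaterals and the hodograph operator}\label{quad.s}
\noindent In this section we show that $\hh$ measures how far certain solutions of \eqref{eq} sag below their boundary values. Assume \eqref{ass}, $n=2$ and $e=(0,1)$. Fix $0\le t_{0}<t_{1}<\infty$ and $\kappa>0$. With $\bar t:=(t_{0}+t_{1})/2$ and $N:=\kappa(t_{1}-t_{0})/2$, consider the rhombi
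$$
\DD_{\kappa}:=\{(s,t)\colon|s|+\kappa|t-\bar t|<N\},\qquad\DD^{*}_{\kappa}:=\{(x,y)\colon|x|+|y|/\kappa<1\}.
$$
As $\kappa\to\infty$, the sets $\DD_{\kappa}$ increase and exhaust the strip $\{t_{0}<t<t_{1}\}$.

\subsection{The linear problem} Let $V=V_{\kappa}\in C^{\infty}(\DD_{\kappa})\cap C(\bar\DD_{\kappa})$ solve
$$
\LL V=0\quad\mbox{in }\DD_{\kappa},\qquad V=|s|\quad\mbox{on }\partial\DD_{\kappa},
$$
see \cite[Theorem 6.13]{gt}. The strong maximum principle for $V\pm s$ gives $V>|s|$ in $\DD_{\kappa}$. The maximum principle in each half $\DD_{\kappa}\cap\{\pm s>0\}$ then gives
\begin{equation}\label{hk}
h_{\kappa}:=\max_{\bar\DD_{\kappa}}(V-|s|)=\max_{t_{0}\le t\le t_{1}}V(0,t)>0.
\end{equation}
We claim that $V\in C^{1}(\bar\DD_{\kappa})$. The datum is affine on each edge, so $V$ is smooth up to the open edges. On the two edges meeting at a vertex, the datum agrees with a single affine function $\ell$. This is $\pm s$ at $(\pm N,\bar t)$, $\kappa(t_{1}-t)$ at $(0,t_{1})$, and $\kappa(t-t_{0})$ at $(0,t_{0})$. Make a linear change of variables so that $\LL$ is the Laplacian at the vertex. In polar coordinates $(\rho,\theta)$ the corner becomes $\{|\theta|<\theta_{0}\}$, with $\theta_{0}<\pi/2$. For $1<\beta<\beta'<\pi/(2\theta_{0})$, the function $\psi:=\rho^{\beta}\cos(\beta'\theta)$ satisfies $\psi\ge\rho^{\beta}/c$, $\Delta\psi\le-\rho^{\beta-2}/c$ and $|D^{2}\psi|\le c\rho^{\beta-2}$. Hence $\LL\psi<0$ for small $\rho$, and comparison gives $|V-\ell|\le c\rho^{\beta}$. Rescaled Schauder estimates up to the edges yield $|DV-D\ell|\le c\rho^{\beta-1}$. This proves the claim, and also that
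\begin{equation}\label{vert}
DV(\pm N,\bar t)=(\pm1,0),\qquad DV(0,t_{1})=(0,-\kappa),\qquad DV(0,t_{0})=(0,\kappa).
\end{equation}

\subsection{The gradient map} The points on the right in \eqref{vert} are the vertices of $\DD_{\kappa}^{*}$. Along an edge of $\DD_{\kappa}$ the tangential derivative of $V$ is constant, so $DV$ maps that edge into the line through the images of its endpoints. Let $\Gamma$ be the union of these four lines. Within $\Gamma$, the map $DV|_{\partial\DD_{\kappa}}$ is homotopic to the map $\partial\DD_{\kappa}\to\partial\DD^{*}_{\kappa}$ that is affine on each edge and agrees with \eqref{vert}. The latter reverses orientation. Therefore
$$
\deg(DV,\DD_{\kappa},X)=\begin{cases}-1&\mbox{if }X\in\DD_{\kappa}^{*},\\ 0&\mbox{if }X\notin\bar\DD_{\kappa}^{*}\cup\Gamma.\end{cases}
$$
Apply (E3) to $V-\langle X,\cdot\rangle$, which is nonconstant because the datum is not affine. Every preimage of $X$ in $\DD_{\kappa}$ is isolated and has negative index. It follows that each $X\in\DD_{\kappa}^{*}$ has exactly one preimage, where $\det D^{2}V<0$, and that points outside $\bar\DD_{\kappa}^{*}\cup\Gamma$ have none. Since the indices are nonzero, $DV$ is an open map on $\DD_{\kappa}$. So $DV(\DD_{\kappa})$ lies in the interior of $\bar\DD_{\kappa}^{*}\cup\Gamma$, which is $\DD_{\kappa}^{*}$. We conclude that $DV\colon\DD_{\kappa}\to\DD_{\kappa}^{*}$ is a diffeomorphism.

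\subsection{The Legendre transform} For $X=DV(z)\in\DD_{\kappa}^{*}$ define $S(X):=\langle X,z\rangle-V(z)$. Then $DS(X)=z$ and $D^{2}S(X)=(D^{2}V(z))^{-1}$, so that
$$
a(DS):D^{2}S=\LL V/\det D^{2}V=0.
$$
To find the boundary values, let $X_{j}=DV(z_{j})\to X=(x,y)\in\partial\DD_{\kappa}^{*}$. Along a subsequence $z_{j}\to z$, with $DV(z)=X$, and so $z\in\partial\DD_{\kappa}$. Suppose that $z$ lies on a closed edge with endpoint $(0,t_{1})$. The function $\langle X,\cdot\rangle-V$ is affine on this edge, with zero tangential derivative at $z$. Hence it is constant there, and $S(X_{j})\to t_{1}y$. Moreover $X$ lies on the line through $(0,-\kappa)$ and one of $(\pm1,0)$, so $y\le0$. For the other two edges we get $S(X_{j})\to t_{0}y$ and $y\ge0$ in the same way. Thus $S$ attains the boundary values
$$
\omega(y):=\min\{t_{0}y,t_{1}y\}.
$$
We extend $S$ by $\omega$ outside $\DD_{\kappa}^{*}$. Comparison with $t_{0}y$ and $t_{1}y$ gives $S\le\omega$. Since $DS\in\DD_{\kappa}$ in $\DD^{*}_{\kappa}$, all difference quotients of $S$ in $y$ lie in $[t_{0},t_{1}]$.

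Finally we compute the depth of $S$. If $(0,t)$ realizes the last maximum in \eqref{hk}, then $DV(0,t)=(x,0)$ for some $|x|<1$, and $S(x,0)=-h_{\kappa}$. So the minimum of $S(\cdot,0)$ is negative, and is attained in $(-1,1)$. At a minimum point we have $DS=(0,t')$ for some $t'$, whence $S=-V(0,t')\ge-h_{\kappa}$. We have proved the following.

\begin{proposition}\label{p.quad}
There is $S\in C(\R^{2})$ that solves \eqref{eq} in $\DD_{\kappa}^{*}$, equals $\omega$ outside $\DD_{\kappa}^{*}$, and satisfies
$$
S\le\omega,\qquad t_{0}\le\frac{S(x,y')-S(x,y)}{y'-y}\le t_{1}\quad(y\ne y'),\qquad\min_{x}S(x,0)=-h_{\kappa}.
$$
\end{proposition}

\noindent The link with \eqref{hdef} is given by the next lemma.

\begin{lemma}\label{l.h}
For $t_{1}<\infty$ we have $\hh(t_{0},t_{1})=\sup_{\kappa}h_{\kappa}$. Moreover, if $e_{j}\to e$, $t_{0}<P_{j}<\infty$, $P_{j}\to P\in(t_{0},\infty]$ and $\hh(e_{j};t_{0},P_{j})\le h<\infty$, then $\hh(e;t_{0},P)\le h$.
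\end{lemma}
\begin{proof}
If $V$ satisfies \eqref{hdef}, then $V_{\kappa}\le V$ by the maximum principle, so $h_{\kappa}\le h$. Conversely, let $h:=\sup h_{\kappa}<\infty$. By interior Schauder estimates, a subsequence of $V_{\kappa}$ converges in $C^{2}_{\rm loc}$ to a function satisfying \eqref{hdef} with $\LL V=0$. This proves the first claim, and shows that the infimum defining $\hh$ is attained by a solution. The second claim follows by applying the same compactness argument to these solutions.
\end{proof}

\section{Ridges of steep saddle graphs}\label{ridge.s}
\noindent In this section we show that a large gradient at one point forces a ridge of fixed length. The equation enters only through the following consequence of ellipticity in two variables: at each point, either $D^{2}u=0$ or $\det D^{2}u<0$.

\subsection{Normalization}\label{norm.s} Let $u\in C^{2}(B_{r}(X_{0}))$ have this property and oscillation at most $Mr$, where $M>0$. Put $H:=4M$ and assume $|Du(X_{0})|>2H$. After translation and scaling, $u$ is defined in $B_{4}$ and has oscillation at most $H$. It is not affine in $B_{1}$, since otherwise $2|Du(0)|\le H$. Let $X_{*}\in B_{1}$ be a point of the closure of $\{D^{2}u\ne0\}$ nearest to the origin. Then $Du(X_{*})=Du(0)$. So there are points $X_{j}\in B_{1}$ with $\det D^{2}u(X_{j})<0$ and $Du(X_{j})\to Du(0)$.

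We will prove our estimates at the points $X_{j}$ and let $j\to\infty$. Moving $X_{j}$ to the origin, rotating, and subtracting a constant, we reach the following situation in the square $Q:=[-2,2]^{2}$:
\begin{equation}\label{nor}
u(0)=0,\qquad\osc_{Q}u\le H,\qquad Du(0)=(0,P),\quad P>2H,\qquad\det D^{2}u(0)<0.
\end{equation}
Set $\delta:=H/P<1/2$ and $w:=u-Py$. Then $w>0$ where $y<-\delta$, and $w<0$ where $y>\delta$.

\subsection{Construction of the ridge} The origin is a nondegenerate saddle point of $w$. Let $\xi$ be an eigenvector for the positive eigenvalue of $D^{2}w(0)$. For small $\varepsilon>0$, the points $\pm\varepsilon\xi$ lie in different components of $Q\cap\{w>0\}$. Otherwise there would be a simple closed polygon in $\{w>0\}\cup\{0\}$ passing through the origin in the direction $\xi$. It would enclose points where $w<0$, contradicting (E4). Again by (E4), both components meet $\partial Q$.

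One of the two, call it $C$, is disjoint from the connected set $Q\cap\{y<-\delta\}$. So $C\subset\{|y|\le\delta\}$, and $C$ meets a vertical side of $Q$. Hence, for $I=[0,2]$ or $I=[-2,0]$, there is a path $\gamma\subset C\cup\{0\}$ in the rectangle $T:=I\times[-2,2]$ joining its two vertical sides. Let $C_{0}$ be the component of $T\cap\{w>0\}$ containing the bottom side, and define
$$
K:=T\setminus C_{0}.
$$
The set $K$ is compact, it contains $\gamma$, and it lies in $\{y\ge-\delta\}$.

Fix $x$ in the interior of $I$, and let $K_{x}:=\{y\colon(x,y)\in K\}$. Let $\sigma\colon[-2,2]\to\R$ have all its difference quotients in $[2H,P]$. We claim that if $y$ maximizes $u(x,\cdot)-\sigma$ over $K_{x}$, then $X=(x,y)$ is an interior point of $K$. There are two cases to exclude.

Suppose $y=2$. Take $(x,y')\in\gamma$. Then $u(x,2)-u(x,y')\le H<2H(2-y')\le\sigma(2)-\sigma(y')$, so $y$ is not a maximum point.

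Suppose $X\in\bar C_{0}$. Since $X\notin C_{0}$, we have $w(X)=0$. The vertical segment from $X$ to the top of $T$ must meet $\gamma$. Indeed, otherwise a small disc around $X$ would miss $\gamma$, and we could join the bottom of $T$ to its top, avoiding $\gamma$, through $C_{0}$, this disc and the segment. That is impossible because $\gamma$ joins the vertical sides. So there is $(x,y')\in\gamma$ with $y'\ge y$. As $x\ne0$ we have $w(x,y')>0$, hence $y'>y$ and
$$
u(x,y')-u(x,y)>P(y'-y)\ge\sigma(y')-\sigma(y).
$$
Again $y$ is not a maximum point, and the claim follows. A translation in $x$ turns $I$ into $[-1,1]$, and we obtain the next statement.

\begin{proposition}\label{p.ridge}
Assume \eqref{nor}. After a translation in $x$, there is a compact set $K\subset[-1,1]\times[-\delta,2]$, on which $|u|\le H$, such that for every $|x|<1$:
\begin{enumerate}[\rm(R1)]
\item $K_{x}$ contains a point $y$ with $|y|\le\delta=H/P$;
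\item if the difference quotients of $\sigma$ lie in $[2H,P]$ and $y$ maximizes $u(x,\cdot)-\sigma$ over $K_{x}$, then $(x,y)$ is an interior point of $K$.
\end{enumerate}
\end{proposition}

\section{Proof of Theorem \ref{t.1}}\label{p1.s}
\noindent We use the solutions from Proposition \ref{p.quad} twice: as upper barriers above the ridge, and then to build steep solutions.

\subsection{The upper bound} Let $u$ solve \eqref{eq} and satisfy \eqref{nor}. Take $K$ from Proposition \ref{p.ridge}, and $S$ from Proposition \ref{p.quad} with $t_{0}=2H$, $t_{1}=P$ and any $\kappa$. We claim that
\begin{equation}\label{cmp}
u-S\le2H\qquad\mbox{on }K.
\end{equation}
On $K\setminus\DD_{\kappa}^{*}$ this holds because $S=\omega\ge-P\delta=-H$. If \eqref{cmp} fails, the set $Z$ of maximum points of $u-S$ on $K$ is therefore a nonempty compact subset of $\DD_{\kappa}^{*}\subset\{|x|<1\}$. By (R2) with $\sigma=S(x,\cdot)$, each point of $Z$ is interior to $K$, hence a local maximum of $u-S$. By (E1), $Z$ is open in $\R^{2}$, which is absurd.

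For $|x|<1$ choose $y$ as in (R1). Then \eqref{cmp} gives
$$
S(x,0)\ge S(x,y)-P\delta\ge u(x,y)-3H\ge-4H.
$$
So $h_{\kappa}\le4H$ for all $\kappa$, and $\hh(2H,P)\le4H$ by Lemma \ref{l.h}.

Now let $u$ be any solution in $B_{1}$ with oscillation at most $M$ and $Du(0)=Pe$, where $|e|=1$ and $P>16M$. We apply the above at the points $X_{j}$ of Section \ref{norm.s}, with $H=4M$, and pass to the limit by Lemma \ref{l.h}. This yields $\hh(e;16M,P)\le\hh(e;8M,P)\le16M$. Hence $\PP(M)\le\QQ(16M)$.

\subsection{The lower bound}\label{low.s} Suppose that $\hh(e;M,P)\le M$ with $16M\le P<\infty$, and let $e=(0,1)$. Take $S$ from Proposition \ref{p.quad} with $t_{0}=M$, $t_{1}=P$ and $\kappa=2$. By Lemma \ref{l.h}, $S(x,0)\ge-M$. Set $\varepsilon:=2M/P\le1/8$ and
$$
S_{+}(x,y):=S(x,y-\varepsilon)+2M,\qquad S_{-}(X):=-S_{+}(-X).
$$
Both functions solve \eqref{eq} in a neighborhood of $\bar B_{1/2}$. From $S\le\omega$ we get $S_{+}\le\min\{Py,3M\}$ in $\bar B_{1/2}$. Hence the odd function
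$$
g_{P}(x,y):=\max\{-3M,\min\{Py,3M\}\}
$$
satisfies $S_{+}\le g_{P}\le S_{-}$ there. Choose a smooth $g$ with $|g|\le3M$ and $|g-g_{P}|\le\min\{M/2,1/P\}$. Let $u_{P}$ be the solution in $B_{1/2}$ with trace $g$, given by (E2). By comparison, $S_{+}-M/2\le u_{P}\le S_{-}+M/2$. Since $S$ is increasing in $y$, we have $S_{+}\ge M$ for $y\ge\varepsilon$. Therefore
\begin{equation}\label{steep}
|u_{P}|\le3M,\qquad u_{P}\ge\frac M2\ \mbox{ for }y\ge\frac{2M}{P},\qquad u_{P}\le-\frac M2\ \mbox{ for }y\le-\frac{2M}{P}.
\end{equation}
In particular $\partial_{y}u_{P}(0,y)\ge P/4$ for some $|y|\le1/8$. Rescaling the disc of radius $1/4$ around this point gives $\PP(24M)\ge P/4$. For $P<16M$ the same inequality holds trivially, since affine solutions give $\PP(24M)\ge12M$. Thus $\QQ(M)\le4\PP(24M)$, and \eqref{two} is proved.

\subsection{The equivalences}\label{equiv.s} Clearly (i) implies (ii). Suppose that (iii) fails. Then $\hh(e;t_{0},\infty)<\infty$ for some $e$ and some $t_{0}\ge0$. For large $M$ we get $\hh(e;M,P)\le M$ for all $P>M$. By \eqref{steep}, the family $\{u_{P}\}_{P\ge16M}$ is bounded and not equicontinuous at the origin. After scaling, this shows that (ii) fails. Finally, if $\PP(M)=\infty$ for some $M$, then $\QQ(16M)=\infty$. So $\hh(e_{j};16M,P_{j})\le16M$ with $P_{j}\to\infty$, and we may assume $e_{j}\to e$. Lemma \ref{l.h} gives $\hh(e;16M,\infty)\le16M$, so (iii) fails. The proof is complete.

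\begin{remark}\label{r.ap}
Let $a$ agree, for large $|z|$, with the normalized coefficient matrix of the Euler-Lagrange equation of \eqref{ap}. There the coefficient matrix of $\LL$ has radial eigenvalue $1$ and angular eigenvalue $(p-1)/(1+|z|^{p})$. Put $\beta:=p/2-1>0$, $m:=|z|^{-\beta}$ and $f:=\sqrt{s^{2}+m^{2}}$. For large $|z|$ we have $\LL m\ge\beta^{2}m/|z|^{2}$. The vector $(mDs-sDm)/f$ has radial component at most $(1+\beta)m/|z|$ and angular component at most $1$ in absolute value. The chain rule therefore gives $\LL f\le\LL m+c\,m/|z|^{2}$. So $V=f-Cm$ violates (iii) for large $C$, which recovers the failure of gradient estimates for $p>2$ found in \cite{def26}.
\end{remark}

\section{Proof of Theorem \ref{t.2}}\label{p2.s}
\noindent Here the coefficients are arbitrary and no comparison solutions are available. We study the height of the ridge instead. Let $M>0$ be the oscillation of $u$ divided by $r$, and $H=4M$. Since $\ER\ge1$, we have $\int_{0}^{20H}t\dd t/\ER(t)\le200H^{2}$. So by Section \ref{norm.s} it is enough to show that \eqref{nor} and $P>20H$ imply
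\begin{equation}\label{goal}
\int_{20H}^{P}\frac{t\dd t}{\ER(t)}\le6400H^{2}.
\end{equation}

\subsection{The ridge function} With $K$ as in Proposition \ref{p.ridge}, define
$$
\Phi(x,t):=\max_{y\in K_{x}}\,(u(x,y)-ty),\qquad|x|<1,\quad2H\le t\le P.
$$
Since $K\subset\{y\ge-\delta\}$ and (R1) holds, we have $|\Phi|\le2H$. The function $\Phi$ is upper semicontinuous because $K$ is compact. If $y$ realizes the maximum at $(x,t)$, then (R2) gives
\begin{equation}\label{touch}
\Phi(x',t')-u(x',y')+t'y'\ge0\quad\mbox{for }(x',t',y')\mbox{ near }(x,t,y),
\end{equation}
with equality at $(x,t,y)$. Taking $y'=y$ shows that $\Phi$ is also lower semicontinuous. It shows too that $\Phi+c_{0}x^{2}$, with $c_{0}:=\max_{K}|D^{2}u|$, is locally supported from below at each point by a convex function. Hence $\Phi+c_{0}x^{2}$ is convex.

By Alexandrov's theorem \cite[Chapter 6]{eg}, $\Phi$ is twice differentiable almost everywhere. Its distributional Hessian is a measure with nonnegative singular part, and the density of the absolutely continuous part is the pointwise Hessian. We denote pointwise derivatives by subscripts.

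Let $(x,t)$ be a point of twice differentiability, and $y$ as above. The first order conditions in \eqref{touch} give $Du(x,y)=(\Phi_{x},t)$. The second order conditions give, for all $\xi,\tau,\eta\in\R$,
$$
(\Phi_{xx}-u_{xx})\xi^{2}+2\Phi_{xt}\xi\tau+\Phi_{tt}\tau^{2}-2u_{xy}\xi\eta+2\tau\eta-u_{yy}\eta^{2}\ge0.
$$
With $\xi=0$ we get $u_{yy}<0$ and $\Phi_{tt}\ge1/|u_{yy}|$. In particular $D^{2}u$ has eigenvalues $\lambda_{-}<0<\lambda_{+}$, and $|u_{yy}|\le|\lambda_{-}|$. With $\tau=0$, $\xi=1$ and $\eta=-u_{xy}/u_{yy}$ we get $\Phi_{xx}\ge|\det D^{2}u|/|u_{yy}|$. The equation implies $\lambda_{+}/|\lambda_{-}|\ge1/\ER(|Du|)$. Altogether, almost everywhere,
\begin{equation}\label{ma}
\Phi_{xx}>0,\qquad\Phi_{tt}>0,\qquad\Phi_{xx}\Phi_{tt}\ge\frac{1}{\ER\big(\sqrt{\Phi_{x}^{2}+t^{2}}\big)}.
\end{equation}

\subsection{Integration} By \eqref{ma}, $\Phi$ is convex in $x$. As $|\Phi|\le2H$, on $J:=[-1/2,1/2]$ we have $|\Phi_{x}|\le8H\le4t$, and $\int_{J}\Phi_{xx}\dd x\le16H$ for almost every $t$. The Cauchy-Schwarz inequality and \eqref{ma} then give
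$$
1\le\int_{J}\Phi_{xx}\dd x\int_{J}\frac{{\rm d}x}{\Phi_{xx}}\le16H\,\ER(5t)\int_{J}\Phi_{tt}\dd x.
$$
So the convex function $\phi(t):=\int_{J}\Phi(x,t)\dd x$ satisfies $|\phi|\le2H$, and $\phi''\ge1/(16H\ER(5t))$ as measures. Consequently
$$
\int_{2H}^{P}\frac{\min\{t-2H,P-t\}}{16H\,\ER(5t)}\dd t\le\phi(2H)+\phi(P)-2\phi\Big(\frac{2H+P}{2}\Big)\le8H.
$$
For $4H\le t\le P/2$ the minimum is at least $t/2$, so $\int_{4H}^{P/2}t\dd t/\ER(5t)\le256H^{2}$. A change of variable yields \eqref{goal}, and \eqref{osg} follows.

\subsection{Sharpness}\label{sharp.s} Let $\theta\colon\R\to(0,1]$ be smooth, and $F(s,t):=s^{2}/2+\Theta(t)$ with $\Theta''=\theta$. The Euler-Lagrange equation is $\partial_{xx}u+\theta(\partial_{y}u)\partial_{yy}u=0$. Its ellipticity ratio is $1/\theta(t)$, and $\LL=\theta(t)\partial_{ss}+\partial_{tt}$. Suppose that $\int_{0}^{P}t\theta(t)\dd t\le M^{2}$ for some $P\in(0,\infty]$. Then
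$$
V(s,t):=\sqrt{M^{2}+s^{2}}+M-\frac1M\int_{t}^{P}(\tau-t)\theta(\tau)\dd\tau
$$
satisfies $\LL V\le0$ and $|s|\le V\le|s|+2M$ for $0<t<P$. Hence $\QQ(2M)\ge P$, and \eqref{two} gives $\PP(48M)\ge P/4$.

If \eqref{div} fails, let $\theta$ be a mollification, with radius less than $1$, of $t\mapsto1/\ER((|t|-1)_{+})$. Then $1/\theta(t)\le\ER(|t|)$ and $\int_{0}^{\infty}t\theta(t)\dd t<\infty$. We may thus take $P=\infty$, which completes the proof.

The same computation with $\theta(t)=1/\ER(|t|)$, whenever this function is smooth, shows that \eqref{osg} is optimal up to absolute constants. For instance, $\ER(t)=1+t^{2}$ gives the bound $|Du(x_{0})|\le\exp(cM^{2})$, and the square cannot be removed.

\section{Proof of Corollary \ref{c.1}}\label{p3.s}
\noindent Generalized minimizers need not be unique. We first construct a regular one, and then show that any other differs from it by a constant. The two regularity statements are proved together.

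\subsection{A regular minimizer} Let $u$ be a generalized local minimizer in $\Omega$. By slicing in polar coordinates, each point of $\Omega$ is the center of a disc $B\Subset\Omega$ on whose boundary $u$ has a trace $g\in BV(\partial B)\subset L^{\infty}(\partial B)$. Choose smooth, uniformly bounded $g_{j}\to g$ in $L^{1}(\partial B)$.

In case (b) put $F_{j}:=F$. In case (a) let $F_{j}$ be the mollification of $F$ with radius $1/j$. Then $F_{j}\to F$ uniformly, $F_{j}^{\infty}=F^{\infty}$, and \eqref{mu} holds for $F_{j}$ with constants independent of $j$. Let $u_{j}$ be the solution from (E2) with $a=\partial^{2}F_{j}$ and trace $g_{j}$. The functions $u_{j}$ are uniformly bounded. They are also locally equi-Lipschitz: in case (b) by Theorem \ref{t.1}, and in case (a) by Theorem \ref{t.2} with $\ER(t)=c(1+t^{2})$.

Each $u_{j}$ minimizes the relaxed functional defined by $F_{j}$ and $g_{j}$. These functionals converge to $\mathcal{F}_{g}$ uniformly on $BV(B)$. So $\{u_{j}\}$ is a minimizing sequence for $\mathcal{F}_{g}$, and a subsequence converges in $L^{1}(B)$ to a minimizer $v\in W^{1,\infty}_{\rm loc}(B)$. This function solves ${\rm div}\,\partial F(Dv)=0$, which is uniformly elliptic for bounded gradients. By the De Giorgi-Nash theorem and linear theory, $v\in C^{1,\beta}_{\rm loc}(B)$ for all $\beta<1$, and $v$ is smooth if $F$ is.

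\subsection{All minimizers} Both $u$ and $v$ minimize $\mathcal{F}_{g}$. Strict convexity of $F$ gives $\nabla u=Dv$ almost everywhere, so $D(u-v)=D^{s}u$. Write $D^{s}u=\xi|D^{s}u|$ and $\sigma:=\partial F(Dv)$, a continuous divergence-free field. For $0\le\eta\in C^{\infty}_{c}(B)$, differentiate $\mathcal{F}_{g}(u-\varepsilon\eta(u-v))$ at $\varepsilon=0^{+}$. This gives
$$
0\le-\int_{B}(u-v)\langle\sigma,D\eta\rangle\dd X-\int_{B}\eta F^{\infty}(\xi)\dd|D^{s}u|=\int_{B}\eta\big(\langle\sigma,\xi\rangle-F^{\infty}(\xi)\big)\dd|D^{s}u|.
$$
By \eqref{rec}, $D^{s}u=0$ in $B$. So $u-v$ is constant, and $u$ is as regular as $v$.

\subsection{Jumps} Let $F$ be smooth and suppose that (iii) fails. Consider the solutions $u_{P}$ of Sections \ref{low.s}-\ref{equiv.s}. As $P\to\infty$ their traces converge in $L^{1}(\partial B_{1/2})$ to $g:=3M\sgn y$. As above, a subsequence converges to a minimizer $u$ of $\mathcal{F}_{g}$. By \eqref{steep} we have $|u|\le3M$, $u\ge M/2$ in $\{y>0\}$, and $u\le-M/2$ in $\{y<0\}$. The proof is complete.

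\section{Proof of Theorem \ref{t.3}}\label{p4.s}
\noindent We construct an equation with an odd symmetry, and a non-Lipschitz subsolution on one side of the cone where symmetric solutions vanish. Write $x=(x',x'',y)$ and $z=(z',z'',\zeta)$ in $\R^{2}\times\R^{2}\times\R^{n-4}$. Let $J(x',x'',y):=(x'',x',y)$. The constants $c$ depend only on $n$ and $\alpha$.

\subsection{The equation} Regarding $(z')^{\perp}$ and $(z'')^{\perp}$ as vectors in the first and second factor of $\R^{n}$, set
$$
E'(z):=\frac{(z')^{\perp}\otimes(z')^{\perp}}{1+|z|^{2}},\qquad E''(z):=\frac{(z'')^{\perp}\otimes(z'')^{\perp}}{1+|z|^{2}},\qquad m(z):=\tanh\Big(\zeta_{1}(1+|z|^{2})^{\frac{\alpha}{2(1-\alpha)}}\Big).
$$
For a constant $L\ge1$ to be chosen, define the smooth matrix
$$
a:=a_{0}+(e^{Lm}-1)E'+(e^{-Lm}-1)E''.
$$
The vectors $(z')^{\perp}$ and $(z'')^{\perp}$ are orthogonal to each other and to $z$. So $a$ is obtained from $a_{0}$ by replacing at most two eigenvalues, both equal to $1$, with numbers in $[e^{-L},e^{L}]$. Hence $e^{-L}a_{0}\le a\le e^{L}a_{0}$. Equation \eqref{eq} is invariant under the action of $O(2)\times O(2)$ on $(x',x'')$. Since $a(-Jz)=Ja(z)J$, it is also invariant under $u\mapsto-u\circ J$.

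\subsection{The subsolution} Put
$$
\rho:=\sqrt{|x'|^{2}+|x''|^{2}},\qquad G:=\frac{|x'|^{2}-|x''|^{2}}{\rho^{2}},\qquad v:=(2+y_{1})\rho^{\alpha}G,
$$
with $v=0$ where $\rho=0$. Then $v\in C^{0,\alpha}(\bar B_{1})$. We have $\partial_{y_{1}}v=\rho^{\alpha}G$, $D_{x'}v=\lambda'x'$ and $D_{x''}v=\lambda''x''$, where
$$
\lambda':=(2+y_{1})\rho^{\alpha-2}\big(2-(2-\alpha)G\big),\qquad\lambda'':=-(2+y_{1})\rho^{\alpha-2}\big(2+(2-\alpha)G\big).
$$
In $B_{1}\cap\{\rho>0\}$ we have $\lambda'\ge\alpha\rho^{\alpha-2}$ and $\lambda''\le-\alpha\rho^{\alpha-2}$. By rotational symmetry,
$$
E'(Dv):D^{2}v=\frac{\lambda'|D_{x'}v|^{2}}{1+|Dv|^{2}},\qquad E''(Dv):D^{2}v=\frac{\lambda''|D_{x''}v|^{2}}{1+|Dv|^{2}}\le0.
$$
In the sector $\mathcal{C}:=B_{1}\cap\{|x'|>|x''|\}$ we have $0<G\le1$, $|D_{x'}v|\ge\rho^{\alpha-1}/c$ and $1+|Dv|^{2}\le c\rho^{2\alpha-2}$. Therefore
\begin{equation}\label{gain}
E'(Dv):D^{2}v\ge\rho^{\alpha-2}/c,\qquad m(Dv)\ge G/c\qquad\mbox{in }\mathcal{C}.
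\end{equation}
It remains to bound the contribution of $a_{0}$. Write $(x',x'')=\rho\vartheta$, with $\vartheta\in\mathbb{S}^{3}$. Both $\rho^{1-\alpha}Dv$ and $\rho^{2-\alpha}D^{2}v$ extend to smooth functions of $(\rho,\vartheta,y)$ on the compact set $[0,1]\times\mathbb{S}^{3}\times\{|y|\le1\}$, and the first never vanishes. So
$$
\rho^{2-\alpha}\Delta v\qquad\mbox{and}\qquad\rho^{2-\alpha}\langle D^{2}v\,Dv,Dv\rangle/|Dv|^{2}
$$
are smooth on that set. They are invariant under $O(2)\times O(2)$ and odd under $J$, hence vanish where $G=0$. Since $0$ is a regular value of $G$ on $\mathbb{S}^{3}$, both are bounded by $c|G|$. As $0\le tk(t)<1$, this gives $|a_{0}(Dv):D^{2}v|\le c|G|\rho^{\alpha-2}$. Using \eqref{gain}, $e^{Lm}-1\ge Lm$ and $e^{-Lm}-1\le0$, we arrive at
\begin{equation}\label{sub}
a(Dv):D^{2}v\ge(L/c-c)\,G\rho^{\alpha-2}>0\qquad\mbox{in }\mathcal{C},
\end{equation}
once $L=L(n,\alpha)$ is large enough.

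\subsection{Failure of the estimate} The smooth functions
$$
v_{j}:=(2+y_{1})(\rho^{2}+j^{-2})^{\frac{\alpha}{2}-1}(|x'|^{2}-|x''|^{2})
$$
satisfy $|v_{j}|\le3$ and converge to $v$ uniformly in $\bar B_{1}$. Let $u_{j}$ be the solution in $B_{1}$ with trace $v_{j}$, given by (E2). By comparison, $|u_{j}|\le3$ and $u_{j}$ converges uniformly to some $u\in C(\bar B_{1})$. By uniqueness, $u_{j}$ is invariant under $O(2)\times O(2)$ and odd under $J$. So $u_{j}=0=v$ on the cone $\{|x'|=|x''|\}$.

By \eqref{sub}, $v-u_{j}$ has no local maximum in $\mathcal{C}$. Hence $v-u_{j}\le\sup_{B_{1}}|v-v_{j}|$ in $\mathcal{C}$, and in the limit
$$
u(x',0,y)-u(0,0,y)\ge|x'|^{\alpha}\qquad\mbox{for all }(x',0,y)\in B_{1}.
$$
Thus $u$ is not Lipschitz continuous near any point of $B_{1}\cap\{\rho=0\}$, and $\sup_{B_{1/2}}|Du_{j}|\to\infty$. Finally, a solution in $C^{2}(B_{1})\cap C(\bar B_{1})$ with trace $v$ would coincide with $u$, by comparison with $u_{j}$. So there is none, and the proof is complete.

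\begin{remark}\label{r.open}
Theorem \ref{t.3} does not conflict with \cite{lu70}. Our matrix $a$ is not that of a divergence form operator of the kind treated there, and its derivatives grow like $|z|^{\alpha/(1-\alpha)}$, whereas \cite[Theorem 1]{lu70} requires decay like $|z|^{-1}$. We do not know whether the theorem holds for $n=3,4$ in the stated generality. Nor do we know whether, for $n\ge3$, gradient estimates hold for nonvariational equations of minimal surface type whose coefficients are smooth functions of the normal to the graph, up to vertical tangent planes.
\end{remark}

\end{document}
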